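\documentclass[10pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}

\title{Algorithmically unrecognizable manifolds\\ with infinite cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homeomorphism problem for manifolds is undecidable by a theorem of Markov,
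whose proof places the whole difficulty into the fundamental group. On the other
hand, Nabutovsky and Weinberger showed that a closed simply connected manifold
of dimension at least $5$ can be recognized among simply connected manifolds. We
prove that their result already fails for the infinite cyclic group. For every
$n \geq 7$ there is a closed $n$-manifold with fundamental group $\Z$ which no
algorithm recognizes among closed $n$-manifolds with fundamental group $\Z$,
whether up to homeomorphism or up to homotopy equivalence. The same is true for
every finitely presented group with an element of infinite order. Following an
idea of Tancer from dimension $4$, we identify the positive instances by means
of an intersection form.
\end{abstract}

\section{Introduction}

\paragraph{The homeomorphism problem with a known fundamental group.}
Closed manifolds of dimension at least $4$ cannot be classified by an algorithm.
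This goes back to Markov~\cite{markov}. In dimension at least $5$, even the
sphere cannot be recognized, by a theorem of Novikov~\cite{vkf};
see~\cite{fhk} for a recent exposition of both results. In their proofs, an
algorithm fails because it cannot tell whether the fundamental group of the
input is trivial. If the input is promised to be simply connected, the
difficulty disappears. Nabutovsky and Weinberger~\cite{nw} proved that every
closed simply connected smooth or PL manifold of dimension at least $5$ can be
recognized among simply connected manifolds. For dimension $4$ and
homeomorphisms, see~\cite{bastl}.

In this paper we ask what happens if the input is promised to have some other
fixed fundamental group $G$. We say that a closed $n$-manifold $M$ with
$\pi_1(M) \cong G$ is \emph{$G$-unrecognizable} if no algorithm decides, for a
triangulated closed $n$-manifold $M'$ with $\pi_1(M') \cong G$, whether $M'$ is
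homeomorphic to $M$.

Negative results with a fixed fundamental group are known for groups which are
built for this purpose; see~\cite{nw}. We do not know of any earlier answer for
$G = \Z$, or for another infinite abelian group. We will show that
$\Z$-unrecognizable manifolds exist. Thus the homeomorphism problem has a source
of undecidability which does not come from any decision problem about the
fundamental group. (Some other questions are undecidable even for simply
connected spaces, such as the extension problem~\cite{cadek} or the comparison
of all rational homotopy groups~\cite{anick}. In view of~\cite{nw}, these
results do not carry over to the recognition of simply connected manifolds.)

\paragraph{Markov's method and intersection forms.}
Markov turns a group presentation into a $5$-dimensional handlebody and takes
its boundary. If the group is trivial, he identifies this boundary by handle
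slides, after adding auxiliary handles. The argument relies on the fact that the
attaching circles are determined by their homotopy classes.
Tancer~\cite{tancer} observed that this step can be replaced with a
classification theorem: it is enough to determine the intersection form and to
apply the theorem of Freedman~\cite{freedman}. In this way he proved that
$\#_9(S^2 \times S^2)$ is unrecognizable, and Kegel, Li and Ren~\cite{klr} have
since lowered $9$ to $7$.

We use the same idea for $8$-dimensional handlebodies with $4$-handles. Here the
attaching spheres are \emph{not} determined by their homotopy classes. The
missing information is exactly the intersection form, and this leaves room for
encoding a computation without changing $\pi_1$ or $\pi_2$.

\paragraph{Our approach.}
First we need a substitute for group presentations. Let $\Lambda =
\Z[t,t^{-1}]$. Unless stated otherwise, tensor products are taken over $\Z$, and
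$t$ acts on them diagonally. We reorder tensor factors freely.

A \emph{system} consists of
\begin{itemize}
\item a finitely generated free abelian group $A_1$, on which $t$ acts
  trivially;
\item finitely generated free $\Lambda$-modules $A_2$, $A_3$ and $A_4$; and
\item finite sets of \emph{relations} $R_{ij} \subseteq A_i \otimes A_j$ for
  $ij \in \{12, 13, 24, 34\}$.
\end{itemize}
A system presents an abelian group $E$. This is the quotient of $A_1 \otimes A_2
\otimes A_3 \otimes A_4$ by the subgroup generated by all elements $tz - z$ and
by all elements $r \otimes a \otimes a'$, where $r \in R_{ij}$ and $a, a'$ come
from the two factors other than $A_i, A_j$. A \emph{word} is an expression $w =
a_1 \otimes a_2 \otimes a_3 \otimes a_4$ with $a_i \in A_i$. The \emph{word
problem} of the system asks whether a given word is zero in $E$.

\begin{theorem}
\label{t:reduction}
For every system there is a closed smooth $7$-manifold $M_0$ and an algorithm
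which assigns to every word $w$ a triangulation of a closed smooth $7$-manifold
$M_w$, such that all these manifolds have fundamental group $\Z$ and
\begin{enumerate}[(i)]
\item if $w = 0$ in $E$, then $M_w$ is diffeomorphic to $M_0$;
\item if $w \neq 0$ in $E$, then $M_w$ is not homotopy equivalent to $M_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{t:system}
There is a system with undecidable word problem.
\end{theorem}

The two theorems together answer our question for $G = \Z$.

\begin{corollary}
\label{c:seven}
There is a $\Z$-unrecognizable closed smooth $7$-manifold.
\end{corollary}

With a little more work, we can change both the dimension and the group.

\begin{theorem}
\label{t:general}
Let $n \geq 7$ and let $G$ be a finitely presented group which contains an
element of infinite order. Then there is a $G$-unrecognizable closed smooth
$n$-manifold.
\end{theorem}

Corollary~\ref{c:seven} and Theorem~\ref{t:general} remain valid if
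homeomorphism is replaced with PL homeomorphism or with homotopy equivalence. In
particular, homotopy equivalence of finite simplicial complexes with fundamental
group $\Z$ is undecidable. Our results say nothing about dimensions $4$, $5$
and~$6$.

\paragraph{Proof method.}
The manifold $M_w$ bounds a handlebody whose second homotopy group is $A_1
\oplus \dots \oplus A_4$. Its $4$-handles are attached along sums of Whitehead
products. The relations give handles in the radical of the intersection form,
and $w$ gives one hyperbolic pair. The role of Freedman's theorem is played by
Wall's classification of handlebodies~\cite{wall62, wall66}. It turns every
defining relation of $E$ into a diffeomorphism, once we add a move which comes
from the handle decomposition of $(S^2)^4$. This move is an analogue of the IHX
relation known from the calculus of claspers~\cite{habiro}.

The negative instances are detected by a triple Massey product with local
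coefficients. In the simply connected rational setting, the corresponding
invariant is the Bianchi--Massey tensor of Crowley and Nordstr\"om~\cite{cn},
who also compute it from a coboundary.

For Theorem~\ref{t:system} we simulate a machine of Minsky~\cite{minsky}. Such
simulations are a standard tool for solvable groups and Lie algebras; see the
survey of Kharlampovich and Sapir~\cite{ks}. In our case, the factors $A_2$,
$A_3$ and $A_4$ describe three pebbles on a line, and their mutual distances
serve as two counters. The factor $A_1$ has no position. Therefore finitely many
relations allow it to carry a state between pebbles which are arbitrarily far
apart.

\paragraph{Organization of the paper.}
We construct $M_w$ and prove Theorem~\ref{t:reduction}(i) in
Section~\ref{s:forms}. Part~(ii) is proved in Section~\ref{s:massey}.
Section~\ref{s:system} contains the proof of Theorem~\ref{t:system} and can be
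read independently. Theorem~\ref{t:general} is deduced in
Section~\ref{s:general}.

\paragraph{Terminology used.}
We refer to~\cite{hatcher} for Whitehead products and local coefficients, and
to~\cite[Chapter~5]{wall99} for equivariant intersection numbers. Manifolds are
smooth and oriented, and corners are smoothed without comment. The universal
cover of a space $Z$ is denoted $\wt Z$, and $\natural$ stands for the boundary
connected sum. The ring $\Lambda$ carries the involution $\bar t = t^{-1}$.

\section{Diffeomorphisms from intersection forms}
\label{s:forms}

In this section and the next one, we fix a system and set $A := A_1 \oplus A_2
\oplus A_3 \oplus A_4$. Let $k_i$ be the rank of $A_i$ (over $\Z$ for $i=1$ and
over $\Lambda$ otherwise). Consider the $3$-dimensional complex
\[
 X := \Bigl(S^1 \times \bigvee_{k_1} S^2\Bigr) \vee \bigvee_{k_2+k_3+k_4} S^2 .
\]
Then $\pi_1(X) = \Z$, the cover $\wt X$ is homotopy equivalent to a wedge of
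$2$-spheres, and $\pi_2(X) = A$. Let $\Gamma := \pi_3(X)$, regarded as a
$\Lambda$-module. The Whitehead product $[\cdot,\cdot] \colon A \times A \to
\Gamma$ is bilinear, symmetric and equivariant.

Let $T$ be a smooth regular neighborhood of $X$ in $\R^8$. It has handles of
index at most $3$, thus the pair $(T, \partial T)$ is $4$-connected. In
particular, $\pi_i(\partial T) = \pi_i(X)$ for $i \leq 3$ and $H_3(\partial \wt
T) = 0$.

We will use the following remark twice. Every element of $\pi_3(T)$ or
$\pi_3(\partial T)$ factors through a wedge of $2$-spheres, and $\pi_2(\SO) =
0$. Hence
\begin{equation}
\label{e:framings}
 \text{every map $T \to \SO$ or $\partial T \to \SO$ is zero on $\pi_3$.}
\end{equation}

\paragraph{Admissible manifolds and their triples.}
A manifold $N$ is \emph{admissible} if it is obtained from $T$ by attaching
finitely many $4$-handles and it is stably parallelizable. We call a framing of
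an attaching sphere \emph{good} if the stable tangent trivialization of $T
\subseteq \R^8$ extends over the handle. By~\eqref{e:framings}, any other stable
trivialization gives the same notion. Thus $N$ is admissible if and only if all
the framings are good.

A \emph{triple} $\dd = (F, \lambda, \rho)$ consists of a free $\Lambda$-module
$F$ with a finite basis, a Hermitian form $\lambda$ on $F$ whose diagonal
entries have even constant terms, and a $\Lambda$-linear map $\rho \colon F \to
\Gamma$. Two triples are \emph{equivalent} if they become equal after a sequence
of the following changes of basis: a permutation; multiplication of one element
by $\pm t^k$; addition of a $\Lambda$-multiple of one element to another one. We
write $\oplus$ for the orthogonal sum of triples.

An admissible manifold $N$ determines a triple up to equivalence. The module is
$F = H_4(\wt N) \cong H_4(\wt N, \wt T)$, with the basis given by oriented lifts
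of the $4$-handles. The map $\rho$ records the homotopy classes of the attaching
spheres, and $\lambda$ is the equivariant intersection form. The parity
condition holds because the Wu classes of $\wt N$ vanish. As $H_3(\partial \wt
T) = 0$, lifts of disjoint $3$-spheres in $\partial T$ have well-defined linking
numbers, and the matrix of $\lambda$ is the equivariant linking matrix of the
framed attaching link.

The next proposition is the form of Wall's classification~\cite{wall62, wall66}
that we need. We include a proof, as we do not have a reference for this exact
statement.

\begin{proposition}
\label{p:wall}
\begin{enumerate}[(i)]
\item Every triple is the triple of an admissible manifold.
\item Admissible manifolds with equivalent triples are diffeomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $\pi_2(\SO(4)) = 0$ and that $\pi_3(\SO(4)) \to \pi_3(\SO)$ is onto.
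The kernel of this map is infinite cyclic, generated by the class of the tangent
bundle of $S^4$, whose Euler number is $2$.

For (i), we represent the values of $\rho$ on the basis by disjoint embedded
spheres in $\partial T$ with chosen lifts, and we equip them with good framings.
This gives an admissible manifold with the correct $F$ and $\rho$. It remains to
correct the linking matrix. Pushing a finger of one sphere through another
sphere, along a suitable arc, changes their linking number by any prescribed
$\pm t^k$. Pushing a sphere through itself changes its diagonal entry by
$\pm(t^k + t^{-k})$, for any prescribed $k \neq 0$. A stably trivial change of
framing changes this entry by $\pm 2$. These operations preserve the homotopy
classes and the goodness of the framings, and they suffice to reach $\lambda$.

For (ii), the allowed changes of basis are realized by relabelling the handles,
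by changing their lifts and orientations, and by handle slides. Thus we may
assume that the two framed attaching links $L$ and $L'$ have the same homotopy
classes and the same linking matrix. A generic homotopy between the chosen lifts
projects to an immersion of cylinders $S^3 \times [0,1]$ into $\partial T \times
[0,1]$, from $L$ to $L'$.

For each cylinder, the obstruction to extending the given framings over its
normal bundle lies in $\pi_3(\SO(4))$. It is stably trivial because both
framings are good. A local double point changes the relative Euler number by
$\pm 2$ and keeps the stable class. Hence, after adding such double points, the
framings extend.

The equivariant intersection matrix of the framed cylinders is, up to sign, the
difference of the linking matrices of $L$ and $L'$. So it is zero. Its diagonal
entries are $\mu + \bar\mu$, where $\mu \in \Lambda/\{x - \bar x\}$ is the
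self-intersection number of the cylinder. The map $\mu \mapsto \mu + \bar\mu$ is
injective on this quotient, thus $\mu = 0$ as well. The Whitney trick, in
dimension $8$, now removes all double points. We get a framed concordance from
$L$ to $L'$ of codimension~$4$. By a theorem of Hudson~\cite{hudson}, a smooth
concordance of codimension at least $3$ is ambient isotopic to the product
concordance, keeping the bottom fixed. Therefore $L$ and $L'$ are isotopic as
framed links.
\end{proof}

We write $N(\dd)$ for the admissible manifold with triple $\dd$ and we set
$M(\dd) := \partial N(\dd)$. The pair $(N(\dd), M(\dd))$ is $3$-connected. Hence
$M(\dd)$ has fundamental group $\Z$ and second homotopy group $A$.

It will be useful to describe $\rho$ homologically. Build an Eilenberg--MacLane
space $K = K(A,2)$ from $\wt T$ by attaching cells of dimension at least $4$.
The relative Hurewicz theorem gives
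\[
 H_4(K) \cong H_4(K, \wt T) \cong \pi_4(K, \wt T) \cong \pi_3(\wt T) = \Gamma .
\]
By naturality,
\begin{equation}
\label{e:rho}
 \text{$\rho \colon H_4(\wt N) \to H_4(K)$ is induced by the map $\wt N \to K$
 which is the identity on $\pi_2$.}
\end{equation}

\paragraph{Hyperbolic pairs and the manifold $(S^2)^4$.}
For $\alpha, \beta \in \Gamma$, let $\hh(\alpha,\beta)$ be the triple with basis
$e, f$, where
\[
 \lambda(e,e) = \lambda(f,f) = 0, \qquad \lambda(e,f) = 1, \qquad
 \rho(e) = \alpha, \qquad \rho(f) = \beta .
\]
For $a_1, \dots, a_4 \in A$ we set
\[
 \jj(a_1,a_2,a_3,a_4) := \hh([a_1,a_2],[a_3,a_4]) \oplus
 \hh([a_1,a_3],[a_2,a_4]) \oplus \hh([a_1,a_4],[a_2,a_3]).
\]

These triples have an explicit model. The product handle decomposition of $Q :=
(S^2)^4$ has $1$, $4$, $6$, $4$ and $1$ handles of index $0$, $2$, $4$, $6$ and
$8$, respectively. Let $P \cong \natural_4 (S^2 \times D^6)$ be the union of the
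handles of index at most $2$, and let $b_1, \dots, b_4 \in \pi_2(P)$ correspond
to the four factors. The $4$-handles are attached to $P$ along the six products
$[b_i,b_j]$. The corresponding classes in $H_4(Q)$ have intersection number $1$
for complementary pairs of indices, and $0$ otherwise.

Attach to $T \natural P$ four $3$-handles along $2$-spheres which represent $b_i
- a_i$. We take the $i$th sphere to be the $i$th copy of $S^2 \times
\mathrm{pt}$, tubed to a sphere in $\partial T$. Then the $3$-handles cancel the
$2$-handles of $P$. We get $T$ back, and $b_i$ is identified with $a_i$. By
general position, the four $2$-spheres avoid the attaching spheres of the
$4$-handles of $Q$. So, if $P'$ is the union of $P$ with some of these
$4$-handles, we can form
\begin{equation}
\label{e:model}
 (T \natural P') \cup (\text{the four $3$-handles}).
\end{equation}
This manifold is $T$ with $4$-handles attached along the corresponding products
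$[a_i,a_j]$, and its intersection form is inherited from $Q$. It is stably
parallelizable, because $Q$ is and because $\pi_2(\SO) = 0$. Thus it is
admissible.

\begin{lemma}
\label{l:moves}
Let $\dd$ be a triple, $\beta \in \Gamma$ and $a_1, \dots, a_4 \in A$. Then
\begin{enumerate}[(i)]
\item $M(\dd \oplus \hh(0,\beta))$ is diffeomorphic to $M(\dd)$;
\item $M(\dd \oplus \jj(a_1,a_2,a_3,a_4))$ is diffeomorphic to $M(\dd)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we first realize the orthogonal sum of $\dd$ and one basis element $f$
with $\lambda(f,f) = 0$ and $\rho(f) = \beta$. Then we attach one more handle
along a small meridian of the attaching sphere of $f$, with the trivial framing.
The result is admissible with triple $\dd \oplus \hh(0,\beta)$. After the
surgery corresponding to $f$, the framed meridian is isotopic to the belt sphere
of $f$. Hence the last surgery undoes the previous one.

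For (ii), let $P'$ contain all six $4$-handles and let $N_1$ be the
manifold~\eqref{e:model}. Its triple is $\jj(a_1,a_2,a_3,a_4)$.

First we identify $\partial N_1$. The closure of $Q \setminus P'$, turned upside
down, is again $\natural_4(S^2 \times D^6)$, and its four spheres represent the
four factors of $Q$. Moreover, $P$ has an orientation reversing diffeomorphism
which is trivial on $\pi_2$. Thus there is an orientation preserving
diffeomorphism $\partial P' \to \partial P$ which preserves the classes $b_i$.
Now $\partial N_1$ arises from $\partial T \# \partial P'$, and $\partial T$
arises from $\partial T \# \partial P$, by surgery on four $2$-spheres in the
classes $b_i - a_i$. Homotopic links of $2$-spheres in a $7$-manifold are
isotopic, and their framings are unique because $\pi_2(\SO(5)) = 0$. We obtain
an orientation preserving diffeomorphism $\psi \colon \partial T \to \partial
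N_1$ which is the identity on $\pi_1 = \Z$ and on $\pi_2 = A$.

Write $N(\dd) = T \cup U$, where $U$ is a collar of $\partial T$ together with
the $4$-handles. Set $N_2 := N_1 \cup_\psi U$. Then $\partial N_2 = M(\dd)$. By
general position, the attaching spheres of the handles of $U$ avoid the belt
spheres of the six $4$-handles of $N_1$. So $N_2$ is obtained from $T$ by
attaching $4$-handles. By~\eqref{e:framings}, a stable trivialization of $N_1$
extends over $U$. Hence $N_2$ is admissible.

It remains to find the triple of $N_2$. We cap the lifted cores of the handles
of $U$ with $4$-chains in $\partial \wt T$, obtaining classes $g_1, \dots, g_r
\in H_4(\wt U)$. In $N(\dd)$ they form the basis of $\dd$. In $N_2$ they have
the same mutual intersection numbers and they are orthogonal to $H_4(\wt N_1)$.
They differ from the basis elements given by the handles of $U$ only by elements
of $H_4(\wt N_1)$, which is an allowed change of basis. Finally, $\wt U$ is
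simply connected, so a map $\wt U \to K$ is determined up to homotopy by its
effect on $\pi_2$. By~\eqref{e:rho}, $\rho(g_i)$ is therefore the same in $N_2$
as in $N(\dd)$. Thus the triple of $N_2$ is equivalent to $\dd \oplus
\jj(a_1,a_2,a_3,a_4)$, and we conclude by Proposition~\ref{p:wall}(ii).
\end{proof}

\paragraph{The manifolds $M_0$ and $M_w$.}
We need one auxiliary set of relations. Let $R_{14}$ consist of the tensor
products of a basis element of $A_1$ with a basis element of $A_4$. Because $t$
acts trivially on $A_1$, this finite set generates $A_1 \otimes A_4$ as a
$\Lambda$-module.

Let $\rr = (F_0, 0, \rho)$ be the triple with the zero form and with one basis
element for each member of
\[
 R_{12} \cup R_{13} \cup R_{24} \cup R_{34} \cup R_{14}.
\]
The map $\rho$ sends the basis element of a relation $\sum_k c_k \otimes c'_k$
to $\sum_k [c_k, c'_k]$. For a word $w = a_1 \otimes a_2 \otimes a_3 \otimes
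a_4$ we define
\[
 M_0 := M(\rr), \qquad M_w := M\bigl(\rr \oplus \hh([a_1,a_2],[a_3,a_4])\bigr).
\]

Let us check that $M_w$ can be constructed algorithmically. Let $P''$ be the
union of $P$ and the two $4$-handles of $Q$ attached along $[b_1,b_2]$ and
$[b_3,b_4]$. We perform the construction~\eqref{e:model} with $N(\rr)$ and $P''$
in place of $T$ and $P'$. The result is admissible with triple $\rr \oplus
\hh([a_1,a_2],[a_3,a_4])$. Therefore $M_w$ is obtained from the \emph{fixed}
manifold $M_0 \# \partial P''$ by surgery on four disjoint $2$-spheres in the
classes $b_i - a_i$. In this range of dimensions, the choice of the spheres and
of their framings does not matter, either smoothly or in the PL category. Given
$w$, we find such PL spheres and their product neighborhoods by a search through
subdivisions of a fixed triangulation. Then we triangulate the result of the
surgery.

\begin{proof}[Proof of Theorem~\ref{t:reduction}(i)]
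Let $\HH$ be the commutative monoid of finite formal sums of triples
$\hh(\alpha,\beta)$. For $z, z' \in \HH$ we write $z \sim z'$ if $M(\rr \oplus z
\oplus y)$ and $M(\rr \oplus z' \oplus y)$ are diffeomorphic for every $y \in
\HH$. This relation is a congruence. Let $\langle \alpha, \beta \rangle$ be the
class of $\hh(\alpha,\beta)$ in the monoid $\HH/{\sim}$. We claim that
\begin{align}
 \langle \alpha,\beta \rangle &= \langle \beta,\alpha \rangle
   = \langle t\alpha, t\beta \rangle, \label{e:sym} \\
 \langle \alpha,\beta \rangle &= 0 \quad \text{if } \alpha \in \rho(F_0),
   \label{e:rel} \\
 \langle \alpha,\beta \rangle + \langle \alpha,\beta' \rangle
   &= \langle \alpha, \beta + \beta' \rangle . \label{e:add}
\end{align}
Each of these follows from Proposition~\ref{p:wall}(ii) and
Lemma~\ref{l:moves}(i) by a change of basis. For~\eqref{e:sym}, we pass from
$e,f$ to $f,e$ or to $te,tf$. For~\eqref{e:rel}, we write $\alpha = \rho(g)$
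with $g \in F_0$ and replace $e$ with $e-g$. As $g$ lies in the radical of the
form, this turns $\hh(\alpha,\beta)$ into $\hh(0,\beta)$. For~\eqref{e:add}, let
$e,f,e',f'$ be the basis of $\hh(\alpha,\beta) \oplus \hh(\alpha,\beta')$. In
the basis $e$, $f+f'$, $e'-e$, $f'$, this triple becomes
$\hh(\alpha,\beta+\beta') \oplus \hh(0,\beta')$.

It follows that $\langle \alpha, -\beta \rangle$ is inverse to $\langle
\alpha,\beta \rangle$. Thus $\HH/{\sim}$ is an abelian group and $\langle
\cdot,\cdot \rangle$ is bilinear. We define a homomorphism from $A_1 \otimes A_2
\otimes A_3 \otimes A_4$ to this group by
\[
 \Theta(a_1 \otimes a_2 \otimes a_3 \otimes a_4) :=
 \langle [a_1,a_2],[a_3,a_4] \rangle .
\]
By~\eqref{e:sym} and~\eqref{e:rel}, $\Theta$ vanishes on the elements $tz - z$
and on the elements coming from $R_{12}$ and $R_{34}$. Due to the relations
$R_{14}$, we have $[a_1,a_4] \in \rho(F_0)$ for all $a_1 \in A_1$ and $a_4 \in
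A_4$. Hence Lemma~\ref{l:moves}(ii) and~\eqref{e:rel} give a second formula,
\[
 \Theta(a_1 \otimes a_2 \otimes a_3 \otimes a_4) =
 -\langle [a_1,a_3],[a_2,a_4] \rangle .
\]
It shows that $\Theta$ also vanishes on the elements coming from $R_{13}$ and
$R_{24}$. So $\Theta$ factors through $E$. If $w = 0$ in $E$, then $\Theta(w) =
0$. Taking $y$ empty in the definition of $\sim$, we see that $M_w$ is
diffeomorphic to $M_0$.
\end{proof}

\section{Distinguishing the manifolds by Massey products}
\label{s:massey}

A homotopy equivalence $M_w \to M_0$ need not respect the splitting of $\pi_2$
into the modules $A_i$. For this reason, we will distinguish the two manifolds
by a property which does not refer to this splitting.

\paragraph{Essential products.}
Let $Z$ be a connected CW complex. Consider $\pi_1(Z)$-modules $B$, $B'$, $B''$,
$C$, $C'$ and $D$ with equivariant bilinear products
\[
 B \times B' \to C, \qquad B' \times B'' \to C', \qquad
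 C \times B'' \to D, \qquad B \times C' \to D,
\]
such that $(bb')b'' = b(b'b'')$. Let $x$, $x'$ and $x''$ be $2$-cocycles with
local coefficients in $B$, $B'$ and $B''$. Assume that the cup products satisfy
$xx' = \delta y$ and $x'x'' = \delta y'$ for some $3$-cochains $y$ and $y'$ with
coefficients in $C$ and $C'$. Then $yx'' - xy'$ is a cocycle. Its class in
\[
 H^5(Z;D) \big/ \bigl(H^3(Z;C)\, x'' + x\, H^3(Z;C')\bigr)
\]
is the \emph{Massey product}. It depends only on the cohomology classes of
$x,x',x''$, and it is natural with respect to maps. The subgroup in the
denominator is the \emph{indeterminacy}.

We say that $Z$ \emph{has an essential product} if some such Massey product is
nonzero, for some choice of the coefficients. This property is invariant under
homotopy equivalences.

\paragraph{Cohomology of admissible manifolds.}
Let $N$ be admissible with triple $(F,\lambda,\rho)$ and with boundary $M$. Then
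$N$ is homotopy equivalent to $X$ with $4$-cells attached. In the cellular chain
complex of the universal cover, the differential from degree $3$ is injective.
Thus the differential from degree $4$ is zero. For every $\Lambda$-module $C$ we
get
\[
 H^4(N;C) = \Hom_\Lambda(F,C), \qquad
 H^4(N,M;C) \cong H_4(N;C) = F \otimes_\Lambda C, \qquad H^5(N;C) = 0,
\]
where the involution is used to form the tensor product. The map $H^4(N,M;C) \to
H^4(N;C)$ is the adjoint of $\lambda$. (For $C = \Lambda$ this is the definition
of $\lambda$, and the general case follows by naturality in $C$.) In addition,
the restriction $H^2(N;C) \to H^2(M;C)$ is an isomorphism, as $(N,M)$ is
$3$-connected.

\begin{lemma}
\label{l:M0}
The manifold $M_0$ does not have an essential product.
\end{lemma}

\begin{proof}
Let $N = N(\rr)$ and consider three classes whose Massey product is defined on
$M_0$. They extend to $N$. Since $\lambda = 0$, the restriction from $N$ to
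$M_0$ is injective on $H^4$ with any coefficients. Thus the two cup products
vanish already on $N$, and the Massey product is defined there. It is zero
because $H^5(N;D) = 0$. By naturality, it is zero on $M_0$.
\end{proof}

\begin{lemma}
\label{l:Mw}
If $w \neq 0$ in $E$, then $M_w$ has an essential product.
\end{lemma}

\begin{proof}
Let $w = a_1 \otimes a_2 \otimes a_3 \otimes a_4$, $N = N(\rr \oplus
\hh([a_1,a_2],[a_3,a_4]))$ and $M = M_w$. As before, $e,f$ is the basis of the
hyperbolic summand.

First we choose the coefficients and the classes. For $ij \in \{12,13,24,34\}$,
let $C_{ij} := (A_i \otimes A_j)/\Lambda R_{ij}$, and let
\[
 D := (A_2 \otimes A_1 \otimes A_3) \big/
 \bigl(\Lambda R_{12} \otimes A_3 + A_2 \otimes \Lambda R_{13}\bigr).
\]
The tensor product induces equivariant products $D \times A_4 \to E$, $C_{12}
\times C_{34} \to E$ and $C_{13} \times C_{24} \to E$, where $t$ acts trivially
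on $E$. Let $x_i \in H^2(N;A_i) = H^2(X;A_i)$ be represented by the cellular
cocycle which sends each $2$-cell of $\wt X$ to the $A_i$-component of its class
in $A$.

Next we compute $x_ix_j \in H^4(N;C_{ij}) = \Hom_\Lambda(F,C_{ij})$ for the four
pairs $ij$ above. This can be done in $\wt N$, where we use the classical
relation between cup products and Whitehead products~\cite{whitehead}. On a
$4$-cell attached along $\sum_k [c_k,c'_k]$, the class $x_ix_j$ takes the value
\[
 \sum_k \bigl( x_i(c_k) \otimes x_j(c'_k) + x_i(c'_k) \otimes x_j(c_k) \bigr),
\]
up to a universal sign. On the handle of a relation $r$, this value is $r$ if $r
\in R_{ij}$, and $0$ otherwise. In both cases it vanishes in $C_{ij}$. Therefore,
on $N$:
\begin{itemize}
\item $x_1x_3 = 0$ and $x_2x_4 = 0$;
\item $x_2x_1$ sends $e$ to $\pm a_2 \otimes a_1$ and the other basis elements
  to $0$;
\item $x_3x_4$ sends $f$ to $\pm a_3 \otimes a_4$ and the other basis elements
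  to $0$.
\end{itemize}
Hence $x_2x_1$ is the image of the class $u \in H^4(N,M;C_{12})$ which is
Poincar\'e dual to $\pm f \otimes (a_2 \otimes a_1)$. Similarly, $x_3x_4$ is the
image of the dual of $\pm e \otimes (a_3 \otimes a_4)$. So all four products
vanish on $M$. In particular, the Massey product of $x_2$, $x_1$, $x_3$, in this
order, is defined on $M$, with coefficients in $D$.

Consider the homomorphism $\varepsilon \colon H^5(M;D) \to E$ which sends $\xi$
to the value of $\xi x_4$ on the fundamental class of $M$. It vanishes on
$H^3(M;C_{12})\,x_3$, because $x_3x_4 = 0$ in $H^4(M;C_{34})$. It also vanishes
on $x_2\,H^3(M;C_{13})$, by graded commutativity and because $x_2x_4 = 0$ in
$H^4(M;C_{24})$. Thus $\varepsilon$ is zero on the indeterminacy.

It remains to evaluate $\varepsilon$ on one representative of the Massey
product. We represent the classes $x_i$ and $u$ by singular cocycles on $N$,
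denoted by the same letters, with $u$ vanishing on $M$. There are cochains $y$
and $y'$ on $N$ such that
\[
 \delta y = x_2x_1 - u, \qquad \delta y' = x_1x_3 .
\]
The restriction of $\xi := yx_3 - x_2y'$ to $M$ represents the Massey product.
On $N$ we have $\delta(\xi x_4) = -u x_3x_4$. Evaluating on a fundamental chain
of $N$, we get
\[
 \varepsilon(\xi|_M) = \pm \bigl(u \cdot (x_3x_4)\bigr)[N,M]
 = \pm (a_2 \otimes a_1) \cdot (x_3x_4)(f) = \pm w \neq 0 .
\]
Hence $\xi|_M$ does not belong to the indeterminacy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reduction}(ii)]
If $w \neq 0$ in $E$, then $M_w$ has an essential product by Lemma~\ref{l:Mw},
whereas $M_0$ has none by Lemma~\ref{l:M0}.
\end{proof}

\section{Construction of a system with undecidable word problem}
\label{s:system}

Here we prove Theorem~\ref{t:system}. We pass from a machine with one register
to a connectivity problem with two counters, and then to a system.

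\paragraph{Machines with one register.}
Minsky~\cite{minsky} showed that there is a program acting on a single positive
integer, for which it is undecidable whether it halts on a given input, and
which uses only two types of instructions. The first type multiplies the integer
by a constant. The second type tests divisibility by a constant, divides if this
is possible, and branches according to the result.

We split the instructions by residue classes and extend them to all integers by
the same formulas. We obtain a finite set $\Sigma$ of states, including an
initial state $s_0$ and a halting state $s_h$, and finitely many \emph{rules}
\[
 (s_j,\, c_j + d_j k) \longmapsto (s'_j,\, c'_j + d'_j k) \qquad (k \in \Z),
\]
where $s_j, s'_j \in \Sigma$, $c_j, c'_j \in \Z$ and $d_j, d'_j \geq 1$. At most
one rule applies to each element of $\Sigma \times \Z$, and none applies in the
state $s_h$. It is undecidable whether the run from $(s_0,m)$ reaches the state
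$s_h$.

If a rule sends one element to another, then the run from the first one reaches
$s_h$ exactly when the run from the second one does. Thus the run from $(s_0,m)$
reaches $s_h$ if and only if $(s_0,m)$ is connected to $\{s_h\} \times \Z$ in
the \emph{undirected} graph given by the rules. For convenience, we now add a
trivial rule $(s,k) \mapsto (s,k)$ for every $s \in \Sigma$. This does not
affect connectivity.

\paragraph{A graph with two counters.}
We will define a graph $\GG$ on the vertex set $S \times \Z^2$, where $S$ is
finite. Its edges come in finitely many families of the following kinds, where
$s, s' \in S$ and $c,d \in \Z$ are fixed for each family.
\begin{itemize}
\item A \emph{horizontal shift} by $d$ from $s$ to $s'$ joins $(s,x,y)$ with
  $(s',x+d,y)$ for all $x,y$. A \emph{vertical shift} joins $(s,x,y)$ with
  $(s',x,y+d)$ for all $x,y$.
\item A \emph{test $x=c$} between $s$ and $s'$ joins $(s,c,y)$ with $(s',c,y)$
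  for all $y$. A \emph{test $y=c$} joins $(s,x,c)$ with $(s',x,c)$ for all $x$.
\end{itemize}

For each $s \in \Sigma$, the set $S$ contains two states $s^{1}$ and $s^{2}$. We
include the vertical shift by $1$ from $s^1$ to itself and the horizontal shift
by $1$ from $s^2$ to itself. For each rule $j$, the set $S$ contains two states
$j$ and $\hat\jmath$. We include the horizontal shift by $-d_j$ from $j$ to
$\hat\jmath$, the vertical shift by $d'_j$ from $\hat\jmath$ to $j$, the test $y
= c'_j$ between $(s_j)^1$ and $j$, and the test $x = c_j$ between $j$ and
$(s'_j)^2$. The vertices with state $(s_h)^1$ are called \emph{final}.

\begin{lemma}
\label{l:graph}
The vertex $((s_0)^1,m,0)$ is connected to a final vertex of $\GG$ if and only
if the run from $(s_0,m)$ reaches $s_h$.
\end{lemma}

\begin{proof}
We contract all edges coming from shifts. The vertices $(s^1,x,y)$ with fixed
$s$ and $x$ become a single vertex $(s,x)^1$. The vertices $(s^2,x,y)$ with
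fixed $s$ and $y$ become a single vertex $(s,y)^2$. The vertices with state $j$
or $\hat\jmath$ become the cosets of $\Z\cdot(-d_j,d'_j)$ in $\Z^2$.

As $d_j, d'_j \neq 0$, such a coset meets each of the lines $y = c'_j$ and $x =
c_j$ at most once. It meets both of them if and only if it contains $(c_j +
d_jk, c'_j)$ and $(c_j, c'_j + d'_jk)$ for some $k \in \Z$. In this case its two
neighbors are $(s_j, c_j+d_jk)^1$ and $(s'_j, c'_j + d'_jk)^2$. Every other
coset has degree at most $1$ and can be ignored. The trivial rules connect
$(s,k)^1$ with $(s,k)^2$. After we identify these pairs, we are left with a
subdivision of the undirected graph of the machine.
\end{proof}

\paragraph{From the graph to a system.}
Let $*$ be a new symbol. The group $A_1$ has a basis $q_s$, and the modules
$A_2$ and $A_3$ have bases $u_s$ and $v_s$, respectively, where $s$ runs over $S
\cup \{*\}$. The module $A_4$ has a single basis element $o$. The relations are
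the following.
\begin{align}
 & q_s \otimes u_* - q_* \otimes u_s, \quad q_s \otimes v_* - q_* \otimes v_s
   && \text{for each } s \in S \tag{R1} \label{e:r1} \\
 & q_s \otimes u_* - q_{s'} \otimes t^d u_*
   && \text{for each horizontal shift} \tag{R2} \label{e:r2} \\
 & q_s \otimes v_* - q_{s'} \otimes t^d v_*
   && \text{for each vertical shift} \tag{R3} \label{e:r3} \\
 & t^c u_s \otimes o - t^c u_{s'} \otimes o
   && \text{for each test } x = c \tag{R4} \label{e:r4} \\
 & t^c v_s \otimes o - t^c v_{s'} \otimes o
   && \text{for each test } y = c \tag{R5} \label{e:r5} \\
 & q_s \otimes u_*
   && \text{for } s = (s_h)^1 \tag{R6} \label{e:r6}
\end{align}
Each of them lies in one of $A_1 \otimes A_2$, $A_1 \otimes A_3$, $A_2 \otimes
A_4$ and $A_3 \otimes A_4$, as required.

\begin{proof}[Proof of Theorem~\ref{t:system}]
The quotient of $A_1 \otimes A_2 \otimes A_3 \otimes A_4$ by the elements $tz -
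z$ is the free abelian group with basis
\[
 (s,s',s'';x,y) := q_s \otimes t^x u_{s'} \otimes t^y v_{s''} \otimes o,
 \qquad s,s',s'' \in S \cup \{*\}, \quad x,y \in \Z .
\]
We grade this group by the number of symbols among $s,s',s''$ which differ from
$*$. In every relation, each term contains exactly one symbol from $S$. Hence
the grading descends to $E$. The relations in degree $1$ arise by tensoring
\eqref{e:r1}--\eqref{e:r6} with translates of $q_*$, $u_*$, $v_*$ or $o$ in the
two remaining factors.

In \eqref{e:r1}--\eqref{e:r3} and~\eqref{e:r6}, one of the remaining factors is
$A_4$. Since $o$ may be translated arbitrarily and $t$ fixes $q_s$, these
relations apply for all $x$ and $y$. In particular, \eqref{e:r1} identifies
\[
 (s,*,*;x,y) = (*,s,*;x,y) = (*,*,s;x,y),
\]
which leaves one generator in degree $1$ for each vertex $(s,x,y)$ of $\GG$. The
relations \eqref{e:r2} and~\eqref{e:r3} identify the endpoints of the edges
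coming from shifts. The relation~\eqref{e:r4} applies exactly when $x = c$, and
\eqref{e:r5} exactly when $y = c$. So they identify the endpoints of the edges
coming from tests. Finally, \eqref{e:r6} kills the final vertices.

Consequently, the degree $1$ part of $E$ is the free abelian group on those
components of $\GG$ which contain no final vertex. By Lemma~\ref{l:graph}, the
word
\[
 w_m := q_{(s_0)^1} \otimes t^m u_* \otimes v_* \otimes o
\]
is zero in $E$ if and only if the run from $(s_0,m)$ reaches $s_h$. This is
undecidable.
\end{proof}

\section{Other dimensions and other groups}
\label{s:general}

For Theorem~\ref{t:general} we use two operations on manifolds. The first one
raises the dimension and the second one changes the fundamental group. We will
check that neither of them affects the existence of an essential product.

A $5$-connected map induces, for all local coefficients, an isomorphism on $H^k$
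for $k \leq 4$ and an injection on $H^5$. Therefore
\begin{equation}
\label{e:five}
 \text{the source of a $5$-connected map has an essential product if and only
 if its target has one.}
\end{equation}

\paragraph{Raising the dimension.}
Let $M$ be a closed $7$-manifold with $\pi_1(M) = \Z$. We remove an open tubular
neighborhood of a circle generating $\pi_1(M)$ and denote the result by
$M^\circ$. The circle is unique up to isotopy and orientation, so $M^\circ$
depends only on $M$. We set $\sigma_7(M) := M$ and
\[
 \sigma_n(M) := \partial(M^\circ \times D^{n-6}) \qquad \text{for } n \geq 8 .
\]

\begin{lemma}
\label{l:spin}
The closed $n$-manifold $\sigma_n(M)$ has fundamental group $\Z$. It has an
essential product if and only if $M$ has one.
\end{lemma}

\begin{proof}
Let $n \geq 8$ and $Y := \sigma_n(M) = (M^\circ \times S^{n-7}) \cup (\partial
M^\circ \times D^{n-6})$. Up to homotopy, $M$ arises from $M^\circ$ by attaching
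a $6$-cell and a $7$-cell. By~\eqref{e:five}, it is enough to compare $Y$ with
$M^\circ$.

The projection $p \colon Y \to M^\circ$ has a section $i$. By van Kampen's
theorem, both maps are isomorphisms on $\pi_1$. With any local coefficients,
duality and excision give
\[
 H^k(M^\circ \times D^{n-6}, Y) \cong H_{n+1-k}(M^\circ) \cong
 H^{k+6-n}(M,S^1).
\]
This group is zero for $k \leq 3$, because then $k+6-n \leq 1$. So $p^*$ is an
isomorphism on $H^2$. As $p^*$ is injective in all degrees, the Massey product
of three classes is defined on $M^\circ$ exactly when the product of their
pullbacks is defined on $Y$. By naturality with respect to $p$ and $i$, one of
these two products is zero exactly when the other one is.
\end{proof}

\paragraph{Changing the group.}
Let $G$ and $n$ be as in Theorem~\ref{t:general}. We fix a finite $2$-complex
$K_G$ with fundamental group $G$, which contains a circle representing an
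element $g$ of infinite order. Let $V$ be the boundary of a regular neighborhood
of $K_G$ in $\R^{n+1}$. The natural map $V \to K_G$ is $(n-2)$-connected. We
also fix a circle in $V$ representing $g$.

Let $Y$ be a closed $n$-manifold with $\pi_1(Y) = \Z$. We remove tubular
neighborhoods of our circle in $V$ and of a circle generating $\pi_1(Y)$, and we
glue the two boundaries by a sphere bundle isomorphism. We call the result a
\emph{circle sum} of $Y$ and $V$. The choices involved are two orientations and
an element of $\pi_1(\SO(n-1)) = \Z/2$. Thus $Y$ has only finitely many circle
sums up to diffeomorphism.

\begin{lemma}
\label{l:sum}
A circle sum of $Y$ and $V$ has fundamental group $G$. It has an essential
product if and only if $Y$ has one.
\end{lemma}

\begin{proof}
If we glue $S^1 \times D^{n-1}$ back along the common boundary, we attach cells
of dimensions $n-1$ and $n$, and we get a space homotopy equivalent to $Y
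\cup_{S^1} V$. Hence the circle sum admits a $5$-connected map to $Z := Y
\cup_{S^1} K_G$, and $\pi_1(Z) = G$. By~\eqref{e:five}, it is enough to compare
$Z$ with $Y$.

By the Mayer--Vietoris sequence, for any $G$-module as coefficients, the
restriction $H^k(Z) \to H^k(Y)$ is surjective for $k=2$ and bijective for $k
\geq 3$. Therefore a Massey product is defined on $Z$ exactly when its
restriction is defined on $Y$, and it is zero exactly when its restriction is
zero. In particular, an essential product on $Z$ gives one on $Y$.

Conversely, assume that $Y$ has an essential product. We identify $\pi_1(Y)$
with $\langle g \rangle$ and replace each coefficient module $B$ with the
induced module $\Z[G] \otimes_\Lambda B$. This is a direct sum of copies of $B$
indexed by the cosets of $\langle g \rangle$. We multiply elements which belong
to the same coset by the original product, and we let the other products be
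zero. The new products are equivariant and associative. The inclusion of the
summand of the trivial coset and the projection to this summand are
$\Lambda$-linear and preserve the products. Hence our three classes still have a
nonzero Massey product on $Y$ with the new coefficients. They extend to $Z$,
where their product is defined and nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
We take the system from Theorem~\ref{t:system}. Let $W_1, \dots, W_\ell$ be the
circle sums of $\sigma_n(M_0)$ and $V$. Given a word $w$, we construct a
triangulation of some circle sum $W$ of $\sigma_n(M_w)$ and $V$. This is
effective, as we only take products, boundaries and regular neighborhoods of
circles. All these manifolds have fundamental group $G$.

If $w = 0$ in $E$, then $W$ is diffeomorphic to one of the $W_i$ by
Theorem~\ref{t:reduction}(i). If $w \neq 0$, then $W$ has an essential product
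and no $W_i$ has one, by Lemmas~\ref{l:M0}, \ref{l:Mw}, \ref{l:spin}
and~\ref{l:sum}. In this case $W$ is not homotopy equivalent to any $W_i$.

Suppose that for each $i$ there were an algorithm which, among closed
$n$-manifolds with fundamental group $G$, accepts those PL homeomorphic to $W_i$
and rejects those not homotopy equivalent to $W_i$. Running these $\ell$
algorithms on $W$ would solve the word problem of the system. Thus for some $i$
there is no such algorithm. This $W_i$ is $G$-unrecognizable, and the same holds
with respect to PL homeomorphism and homotopy equivalence.
\end{proof}

\end{document}
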